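\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\GL}{GL}

\title{Points in general position need superlinearly many blockers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $b(n)$ be the least number of points that can block all segments spanned by $n$ points in general position in the plane. We prove the Blocking Conjecture, which asserts that $b(n)/n\to\infty$. The best previous lower bound was $(41/13-o(1))n$. As a consequence, blocking all codimension-one simplices spanned by $n$ points in general position in $\rr^d$ takes superlinearly many points, for every $d\ge2$. The proof uses compactness and gives no explicit rate.
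\end{abstract}

\maketitle

\section{Introduction}

Consider a finite set $P\subset\rr^2$ in general position, that is, with no three points on a line. A set $Q$ disjoint from $P$ \emph{blocks} $P$ if it meets the open segment between any two points of $P$. We write $b(n)$ for the least size of a set that blocks some $n$-point set in general position. The \emph{Blocking Conjecture} \cite{PW} says that $b(n)/n$ tends to infinity.

Pach showed that $b(n)\le n\exp(O(\sqrt{\log n}))$ \cite{Pach}. Superlinear lower bounds are known when $P$ is in convex position \cite{Mat} and when the blockers are the midpoints \cite{Pach}. In general, triangulations give $b(n)\ge2n-3$. Using empty pentagons, Dumitrescu, Pach, and T\'oth raised the constant to $25/8$ \cite{DPT}, and Sober\'on recently raised it to $41/13$ \cite{Sob}. Our main result settles the conjecture.

\begin{theorem}\label{thm:main}
We have $\lim_{n\to\infty}b(n)/n=\infty$.
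\end{theorem}

The proof has three parts. Looking at thin strips, we first turn a counterexample into an infinite random configuration whose law is invariant under shears. Next we show that such a configuration with the fewest possible blockers lifts to a projectively rigid configuration in some $\rr^d$. Finally, rigidity forces the linear relations between pairs and their blockers to use few coefficients. Freiman's theorem then gives three collinear points.

The last step is the one Pach used for midpoints \cite{Pach}. We also borrow the length--area method for quasiconformal maps \cite{Ahl}, Kaufman's $L^2$ argument for projections \cite{Kau}, and the idea of agreement tests \cite{RS}. That many collinear triples leave few degrees of freedom was shown in \cite{BDWY,DGOS}. Affinely invariant point processes appear in a different context in \cite{MS}.

Sober\'on also studied $b_d(n)$, the least number of points that can meet the relative interiors of all $(d-1)$-simplices spanned by $n$ points in general position in $\rr^d$. For $d\ge3$ he proved $b_d(n)\ge\binom{d+1}2n+\Omega_d(\log n)$ \cite{Sob}. We improve this as well.

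\begin{corollary}\label{cor:high}
For every $d\ge2$ we have $b_d(n)/n\to\infty$.
\end{corollary}

\Cref{sec:prelim} sets up the limit objects. The three parts of the proof occupy \cref{sec:limit,sec:rigid,sec:arith}, and \cref{cor:high} is deduced at the end of \cref{sec:arith}.

\section{Blocking processes}\label{sec:prelim}

We use an ultrapower of $\rr$ with its usual vocabulary \cite{Gol}. A number is \emph{appreciable} if it is finite and not infinitesimal, $\st$ is the standard part, and $a\ll b$ means that $a/b$ is infinitesimal. Internal measures are always replaced by their Loeb measures. An internal statement that holds for every infinite $N$ holds for all large standard $N$. We also use the pointwise and maximal ergodic theorems for actions of $\zz^2$ and $\rr^2$, with averages over dilates of a convex set \cite{Kre}.

A \emph{configuration} consists of two locally finite labelled sets $P,Q\subset[0,1]\times\rr$, whose points may coincide, and a \emph{blocker} $q(p,p')=q(p',p)\in Q$ for each pair of $P$. We require one axiom.
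\begin{itemize}
\item[(A)] Every finite subset of $P$, together with the blockers of its pairs, is a limit of placements in which the points of $P$ are in general position and each $q(p,p')$ is in the open segment $pp'$.
\end{itemize}
Thus $q(p,p')$ lies on the closed segment $pp'$, and $q(p,\cdot)$ is injective. A convex set with $k$ points of $P$ contains at least $b(k)$ points of $Q$. Two configurations are close if, on a large bounded set, some bijection respects blockers and moves points little. Axiom (A) is preserved by limits.

The group $G=\rr^2$ acts by $(x,y)\mapsto(x,y-a-bx)$. The \emph{tube} $T_m(a,b)$ is the set $\{|y-a-bx|\le m\}$, and $T_m=T_m(0,0)$. A \emph{process} is a random configuration with $G$-invariant law such that $|P\cap T_1|$ and $|Q\cap T_1|$ have finite means, the first being positive. The intensities of $P$ and $Q$ are then $\rho\otimes dy$ and $\sigma\otimes dy$ for finite measures $\rho,\sigma$ on $[0,1]$. The \emph{ratio} of the process is $|\sigma|/|\rho|$. The process is \emph{simple} if no two points of $P$ have the same abscissa.

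Vertical densities exist by Birkhoff's theorem and are unaffected by shears. So in an ergodic process the points $(x,y/N)$ of $P\cap T_N$ and $Q\cap T_N$ almost surely equidistribute according to $\rho\otimes dy$ and $\sigma\otimes dy$.

\begin{lemma}\label{lem:intensity}
In any process, almost surely every pair with different abscissae satisfies $q(p,p')=(1-\lambda)p+\lambda p'$ with $0<\lambda<1$.

Suppose that the process is ergodic and simple, with $|\rho|=1$. Then $\rho$ has no atoms, and ordered pairs of $P$ have intensity $\rho\otimes\rho\otimes dy\,dy'$. The triples $(p,q,p')$ have intensity $\kappa\otimes dy\,dy'$, where $\kappa$ is a probability measure on their abscissae $(x,u,x')$. The $(x,u)$-marginal of $\lambda^{-1}\kappa$ is at most $\rho\otimes\sigma$.
\end{lemma}

\begin{proof}
When $x\ne x'$, the group $G$ acts on the heights $(y,y')$ by all translations. Hence an invariant family of such pairs with locally finite intensity has Lebesgue intensity in $(y,y')$. Consider the pairs whose blocker coincides with $p$, where $p$ coincides with at most $k$ points of $Q$. The expected number with $p\in T_1$ is finite, although $y'$ ranges over $\rr$. So this family is empty, which proves the first claim.

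An atom of $\rho$ would put infinitely many points on a vertical line. Now fix disjoint closed intervals $I,J$. A pair with abscissae in $I\times J$ lies in $T_1(a,b)$ for a set of $(a,b)$ of area $4/|x-x'|$. By equidistribution, the average number of such pairs in $T_1(a,b)$ over a growing window tends to $4\rho(I)\rho(J)$. The ergodic theorem identifies this with the expectation. Likewise, nonvertical pairs in $P\times Q$ have intensity $\rho\otimes\sigma\otimes dy\,dy'$. Finally, $(p,p')\mapsto(p,q)$ is injective and has Jacobian $\lambda$ in the heights.
\end{proof}

The following zero--one law will be applied twice.

\begin{lemma}\label{lem:zero-one}
Let $(p,q,p')$ be an internal random triple in which $p,p'$ are independent with law $\mu$. Suppose that the laws of $(p,q)$ and $(p',q)$ are at most $\mu\otimes\mu'$. Let $h$ be an internal function with $h(q)=(1-\lambda)h(p)+\lambda h(p')$, where $\lambda$ and $1-\lambda$ are almost surely positive and appreciable. Suppose that $\mu'\{h\in J\}=K\mu\{h\in J\}$ for all internal intervals $J$, with $K$ finite. Then the events ``$h$ is finite'' and ``$h$ is infinitesimal'' have $\mu$-measure $0$ or $1$.
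\end{lemma}

\begin{proof}
Let $O$ be the set of finite numbers or the set of infinitesimals. Suppose that $\{h\in O\}$ and, say, $\{h>O\}$ both have positive measure. For small $\eps>0$ choose a quantile $t>O$ such that $B=\{O<h\le t\}$ has positive measure and $\mu\{O<h<t\}\le\eps$. If $h(p)\in O$ and $p'\in B$, then $O<h(q)<t$. Therefore $\mu\{h\in O\}\,\mu(B)\le\mu(B)K\eps$, which fails for small $\eps$.
\end{proof}

\section{From a counterexample to a simple process}\label{sec:limit}

The goal of this section is the following statement.

\begin{proposition}\label{prop:exists}
If $K_0=\liminf b(n)/n$ is finite, then a simple process exists.
\end{proposition}

For each $\eps>0$ there is $C_\eps$ with $b(k)\ge(K_0-\eps)k-C_\eps$ for all $k$. So if $Q$ blocks $P$ and the plane is partitioned into convex sets $D_1,\dots,D_t$, then
\begin{equation}\label{eq:balance}
\sum_i\bigl||Q\cap D_i|-K_0|P\cap D_i|\bigr|\le\bigl||Q|-K_0|P|\bigr|+2\eps|P|+2C_\eps t.
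\end{equation}
Take a hyperfinite set $P$ of infinite size $n$, in general position and with distinct abscissae, blocked by a set $Q$ with $\st(|Q|/n)=K_0$. Choose a blocker for each pair. By \eqref{eq:balance}, every convex polygon with a standard number of sides contains $K_0$ times as many points of $Q$ as of $P$, up to $o(n)$.

\subsection{Three separated slabs}

A \emph{slab} is the part of the plane over a closed interval of abscissae. Let $n_A(\ell)$ be the number of points of $A$ strictly below the line $\ell$. The next lemma is a familiar form of the ham sandwich theorem for separated sets; compare \cite{BHJ}.

\begin{lemma}\label{lem:grid}
Let $A_1,A_3\subset P$ lie in disjoint slabs, and let $A_2$ be any finite set between these slabs. For $0\le s<|A_1|$ and $0\le t<|A_3|$, exactly one line $\ell(s,t)$ joining $A_1$ to $A_3$ has $(n_{A_1},n_{A_3})=(s,t)$. Lines with equal $t$ meet in the slab of $A_3$. The count $n_{A_2}(\ell(s,t))$ is nondecreasing in $s$ and $t$. It increases strictly on leaving a line through a point of $A_2$.
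\end{lemma}

\begin{proof}
If two lines joining $A_1$ to $A_3$ do not meet in one of the two slabs, the upper one has the larger count there. So distinct lines have distinct pairs $(s,t)$, and by counting every pair occurs. Lines with equal $t$ must meet in the slab of $A_3$. They are therefore strictly ordered by $s$ over $A_1$ and $A_2$. The same holds with $s$ and $t$ exchanged.
\end{proof}

We call $(s,t)=(n_{A_1}(\ell),n_{A_3}(\ell))$ the \emph{coordinates} of an arbitrary line $\ell$. Between the slabs, $\ell$ lies above $\ell(s-1,t-1)$ and below $\ell(s+1,t+1)$.

So far the abscissae of $P$ could be spread over infinitely many orders of magnitude. We now rule this out on a substantial part of $P$.

\begin{lemma}\label{lem:slabs}
After restricting to a slab and applying a projective map that preserves vertical lines, the following holds. There are three slabs of $[0,1]\times\rr$ at appreciable distances from each other. There are sets $A_1,A_3\subset P$ in the outer slabs, each of size $\Theta(n)$. An appreciable fraction of the pairs in $A_1\times A_3$ have their blocker in the set $A_2$ of points of $Q$ in the middle slab.
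\end{lemma}

\begin{proof}
\emph{Step 1: a chain of slabs.} The \emph{rank} $r$ of a point is the standard part of the fraction of $P$ to its left. For a rational interval $I$, let $P_I$ be the points of $P$ for which this fraction is in $I$. The \emph{profile} $\pi$ of a line is the list of all numbers $\st(n_{P_I}/n)$. Let $\omega$ be the law of $(\pi,r,r')$ for a random pair of $P$, ordered from left to right.

For a line through a fixed point $p$, the counts on either side of $p$ are monotone in the slope. So the law of the profile of $pq$ and the rank of $q$ is determined by the masses of wedges cut by slabs. It is therefore the same for a random $q\in Q$ as for a random $q\in P$. Let $r''$ be the rank of the blocker of a random pair. Since $q(p,\cdot)$ is injective, the laws of $(\pi,r,r'')$ and $(\pi,r'',r')$ are absolutely continuous with respect to $\omega$.

Disintegration gives a random rule that inserts $r''$ given $(\pi,r,r')$. Apply it in five rounds, each time between all consecutive ranks. We obtain a random chain $(\pi,r_0<\dots<r_{32})$. The laws of $(\pi,r_0,r_{32})$ and of each $(\pi,r_j,r_{j+1})$ are absolutely continuous with respect to $\omega$. The law of $(r_8,r_{12},r_{16})$ is absolutely continuous with respect to that of $(r,r'',r')$. Choose disjoint closed rational intervals $I_0<\dots<I_{32}$ such that the event ``$r_j$ is interior to $I_j$ for all $j$'' has positive probability. Put $P_j=P_{I_j}$, and let $\Sigma_j$ be the slab it spans.

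\emph{Step 2: gradients.} Use the coordinates given by $P_0$ and $P_{32}$, divided by $n$. Each $g_j=\st(n_{P_j}(\ell(s,t))/n)$ is monotone in both variables, and so is differentiable almost everywhere \cite{CC}. Let $\omega_j$ be the law of the coordinates of a line joining $P_j$ to $P_{j+1}$. On our event, the law of the coordinates of $\pi$ is absolutely continuous with respect to Lebesgue measure and to every $\omega_j$. So there is a point $z_0$ where all $g_j$ are differentiable and all $\omega_j$ have positive density.

By \cref{lem:grid}, a pair in $P_j\times P_{j+1}$ is determined by $(n_{P_j},n_{P_{j+1}})$. Hence the density of $\omega_j$ at $z_0$ is at most a constant times $|\det(\nabla g_j,\nabla g_{j+1})|$. Consecutive gradients are therefore independent. Put $\theta_j=\partial_sg_j/\partial_tg_j\in[0,\infty]$.

Take a short step near $z_0$ in direction $(1,-\theta)$, with $\theta>0$. The new line crosses the old one and is above it on the left. If $\theta<\theta_j$, then $g_j$ increases, so the crossing is right of the left end of $\Sigma_j$. If $\theta>\theta_j$, it is left of the right end of $\Sigma_j$. It follows that $\theta_0>\dots>\theta_{32}$. For $\theta_{j+1}<\theta<\theta_j$ the crossing lies in the convex hull of $\Sigma_j\cup\Sigma_{j+1}$.

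\emph{Step 3: bounded cross-ratios.} Fix $j\in\{8,12,16\}$, an abscissa $x_-$ left of $\Sigma_{j-2}$, and an abscissa $x_+$ right of $\Sigma_{j+2}$. We claim that $\tau(x)=(x-x_-)/(x_+-x)$ varies by a finite factor over $\Sigma_j$.

Call a step \emph{left} if $\theta_{j-1}<\theta<\theta_{j-2}$, and \emph{right} if $\theta_{j+2}<\theta<\theta_{j+1}$. Such a step raises the line by some $X>0$ at $x_-$ and lowers it by some $Y>0$ at $x_+$. These quantities are additive, and $X/Y$ is the value of $\tau$ at the crossing. If the claim fails, we can rescale $Y$ so that $X\ll Y$ for left steps and $Y\ll X$ for right steps.

Choose a right vector $v$, a left vector $w$, and an integer $k$ such that $v+w$ is right and $v+kw$ is left. Shrink them so that Step 2 applies to all steps below. Consider the parallelogram with corner $z_0+iw$ and sides $v,w$, for $0\le i<k$. Its diagonal $v+w$ is right. Its two $w$-sides have smaller $Y$ than the diagonal, so both their $X$ and their $Y$ are infinitesimal relative to the $X$ of the diagonal. Hence its two $v$-sides have the same $X$ as the diagonal, up to a factor infinitely close to $1$. Adding along the $k$ parallelograms, the step $v+kw$ from $z_0$ has $Y\ll X$. This is absurd, since it is left.

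Enlarging the arc $(x_-,x_+)$ of the projective line only decreases this cross-ratio. So each of $\Sigma_8,\Sigma_{12},\Sigma_{16}$ has finite Hilbert diameter in the arc bounded by any two abscissae chosen from the other two. Send one abscissa of each slab to a standard point by a projective map. The standard parts of the three images are then disjoint compact arcs. Send a standard point of the gap between $\Sigma_{16}$ and $\Sigma_8$ to infinity, rescale, and take $A_1=P_8$ and $A_3=P_{16}$. The statement about blockers follows from Step 1.
\end{proof}

\subsection{A length--area argument}

We want to look at the configuration near a line chosen according to Lebesgue measure. The difficulty is to show that we see anything at all.

\begin{lemma}\label{lem:process}
There is an ergodic process of ratio $K_0$ in which $\rho$ is not concentrated at one point.
\end{lemma}

\begin{proof}
Let $h(s,t)=n_{A_2}(\ell(s,t))$. The shifts by $\zz^2$ preserve the Loeb measure on the grid of coordinates. The increments of $h$ are nonnegative and have finite mean. Thus for almost every $z$ there are $\alpha,\beta$, constant on orbits, with
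\begin{equation}\label{eq:linear}
h(z+w)=h(z)+\alpha w_1+\beta w_2+o(|w|)\qquad(w\in\zz^2,\ |w|\to\infty).
\end{equation}
Indeed, Birkhoff's theorem gives a limit in each rational direction. The limit is invariant under all shifts, because a fixed increment of $h$ is bounded in probability. Monotonicity makes the convergence uniform in the direction. By \cref{lem:grid,lem:slabs}, $\alpha,\beta>0$ on a set of positive measure.

Let $\Delta_R(z)$ be the region between $\ell(z-(R,0))$ and $\ell(z+(R,0))$, from $x=0$ to the right end of the middle slab. The lines of a row do not cross in this range. By \eqref{eq:balance} and Birkhoff's theorem along rows, for almost every $z$ the region $\Delta_R(z)$ contains $\Theta(R)$ points of $P$ and $K_0+o(1)$ times as many points of $Q$, as $R\to\infty$. Fix a typical $z_0$ with $\alpha,\beta>0$.

The \emph{distance} between two lines is their largest vertical distance over $[0,1]$. For a closed square $\square$ of the grid, let $D(\square)$ be the diameter of the set of all lines with coordinates in $\square$. Fix a large $\Lambda$ and then a small $\eta$, depending on $\alpha,\beta$. A square of large side $R$ is \emph{flat} if $h$ is within $\eta R$ of $\alpha s+\beta t+\text{const}$ on the concentric square $\Lambda\square$. The positive constants $c,C$ below depend only on $\alpha,\beta$ and the slabs.

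\smallskip\noindent\emph{Claim. If $\square$ is flat, two lines whose coordinates lie in $10\square$ and differ by at least $R/10$ are at distance at least $cD(10\square)$.}\smallskip

Let $\ell$ be one of the lines and $r_0$ their distance. Let $U(r),V(r),W(r)$ be the intervals swept by $\alpha n_{A_1},\beta n_{A_3},n_{A_2}$ as $\ell$ moves vertically by at most $r$, with the values at $\ell$ subtracted. Suppose that two counts of some line are interior to the corresponding intervals. Then that line comes within $r$ of $\ell$ in two separated slabs. So it is within distance $Cr$ of $\ell$, and its third count lies in the interval for $Cr$. Apply this to the lines of the grid. As long as we stay in $\Lambda\square$, and up to errors $O(\eta R)$, flatness gives
\[
W(Cr)\supset U(r)+V(r),\quad U(Cr)\supset W(r)-V(r),\quad V(Cr)\supset W(r)-U(r).
\]
For $r=r_0$, two of the three intervals have length at least $cR$. After boundedly many applications, the interiors of $U$ and $V$ contain all values taken on $10\square$. So all lines with coordinates in $10\square$ are within $Cr_0$ of $\ell$. This proves the claim.

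Coordinates jump by at most $2$ when a line moves continuously. Hence, if $\square$ is flat or is a quarter of a flat square, the lines with coordinates interior to $\square$ contain a ball of radius $cD(\square)$.

Let $\square_0$ be the square of side $N=2^jm$ centered at $z_0$, with $m$ and $j$ large and standard. It is flat. Repeatedly split every flat square of side greater than $m$ into quarters, and call the final squares \emph{leaves}. Put $D_0=D(\square_0)$. The balls of different leaves are disjoint, and the end lines of each row of $\square_0$ are at distance at least $cD_0$. Therefore
\[
\sum_{\text{leaves}}D(\square)^2\le CD_0^2,\qquad \sum_{\text{leaves}}\operatorname{side}(\square)D(\square)\ge cND_0.
\]
A square of side at least $m$ is flat if it contains a point where the error in \eqref{eq:linear} is at most $\frac\eta{2\Lambda}\max(|w|,m)$ for all $w$. By the ergodic theorem, for any $\eps>0$ we can fix $m$ so that these points have density at least $1-\eps$ in $\square_0$ for all large $N$. By Cauchy--Schwarz, the nonflat leaves then contribute at most $C\sqrt\eps ND_0$ to the second sum. Take $\eps$ small. The two inequalities now give at least $c(N/m)^2$ flat leaves with $cmD_0/N\le D(\square)\le CmD_0/N$.

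Make $\ell(z_0)$ the $x$-axis and scale heights so that $D_0=N$. The balls of these leaves form a set of lines of area at least $cN^2$, all within distance $N$ of the axis. Between the lowest and highest corner lines of a flat leaf there are a point of $A_1$ and a point of $A_2$. So each of our lines passes within $Cm$ of such points, whose heights are at most $N$ in absolute value.

These points lie in $\Delta_{2^kN}(z_0)$ for a fixed $k$. To see this, recall that the lines of a row meet in the slab of $A_3$. Over the range of $\Delta_R$, their vertical separation is thus at least $c$ times their distance. By the claim, the separation between the axis and $\ell(z_0\pm(R,0))$ is at least $cN$ for $R=N$, and it grows by a factor $1+c$ whenever $R$ doubles.

Let $X_N$ be the part of the configuration in $\Delta_{2^kN}(z_0)$, with abscissae rescaled to $[0,1]$. It has $O(N)$ points, so by transfer we may take its coordinates to be real. Move it by a uniformly random element of $[-CN,CN]^2\subset G$ and take a subsequential limit in law. The limit is $G$-invariant and has finite intensities. With positive probability it has a point of $P$ in the first slab and a point of $Q$ in the middle slab.

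Applying \eqref{eq:balance} to $X_N$ and parallel tubes gives $\mathbb E\bigl||Q\cap T_w|-K_0|P\cap T_w|\bigr|=o(w)$ in the limit. So almost every ergodic component has $|\sigma|=K_0|\rho|$. By (A), also $\sigma\ge K_0\rho$ on every interval, and hence $\sigma=K_0\rho$. In some component, $\rho$ therefore charges both slabs.
\end{proof}

\begin{proof}[Proof of \cref{prop:exists}]
Take the process of \cref{lem:process}, scaled so that $|\rho|=1$. We show that every vertical line contains finitely many points of $P$. Otherwise the points on lines with infinitely many have intensity $\theta>0$. Fix $V$, and call a vertical line \emph{heavy} if it contains at least $V$ points of $P\cap T_m$. For large $m$, with positive probability, the heavy lines contain at least $\theta m$ points of $P\cap T_m$, these are not all on one line or $P\cap T_m$ has another abscissa, and $T_m$ contains $(2+o(1))m$ points of $P$ and $(2K_0+o(1))m$ points of $Q$.

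There are at most $3m/V$ heavy lines. For each, take the part of $T_m$ strictly between it and an adjacent abscissa of $P\cap T_m$. This rectangle has no point of $P$. By \cref{lem:intensity} and the injectivity of $q(p,\cdot)$, it has at least as many points of $Q$ as the line has of $P\cap T_m$. Each rectangle is chosen at most twice. The rest of $T_m$ consists of at most $3m/V+1$ convex sets, so
\[
|Q\cap T_m|\ge\theta m/2+(K_0-\eps)|P\cap T_m|-C_\eps(3m/V+1).
\]
This is false for $\eps=\theta/8$ and large $V$.

Now keep only the lowest point of $P$ on each vertical line, breaking ties at random. The result is a simple process.
\end{proof}

\section{Rigidity of an optimal process}\label{sec:rigid}

From now on we assume that a simple process exists. Let $K$ be the infimum of the ratios of simple processes. By \cref{lem:intensity}, $K\ge1$.

\subsection{An optimal process}

\begin{lemma}
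Some ergodic simple process has ratio $K$.
\end{lemma}

\begin{proof}
Choose ergodic simple processes with $|\rho_j|=1$ and ratios tending to $K$. Restricting to an interval of abscissae gives a simple process, so $\sigma_j\ge K\rho_j$. By \cref{lem:intensity}, $\lambda^{-1}$ and $(1-\lambda)^{-1}$ have bounded means under $\kappa_j$. Hence, for infinite $j$, \cref{lem:zero-one} applies to every affine function of $x$.

Normalize $x$ to have median $0$, with $|x|$ of median $1$. Then $x$ is finite almost surely. Its standard part has no atom, since an atom would have full mass. Restrict to $|x|\le1$ and rescale. Along a subsequence, $\rho_j$ now converges to a nonzero measure without atoms, and the ratios still tend to $K$. Take a limit in law. The formula for the intensity of pairs shows that the intensity of $P$ converges and that the limit is simple. The intensity of $Q$ can only drop. So the limit has ratio $K$, and so does one of its ergodic components.
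\end{proof}

Fix such a process $Z$, with $|\rho|=1$. By minimality, every point of $Q$ blocks some pair. Fix a realization that satisfies the ergodic theorem for the countably many functions used below. \emph{All tube widths from now on are powers of two.}

Let $N$ be infinite and divide heights by $N$, so that $T=T_N$ becomes $[0,1]\times[-1,1]$. Let $\mu_P,\mu_Q$ be the counting measures on $P\cap T$ and $Q\cap T$, divided by $2N$. Their masses are $1$ and $K$, and every line is null. For a random pair, the law of $(p,q(p,p'))$ is at most $\mu_P\otimes\mu_Q$. In particular, $\lambda$ and $1-\lambda$ are almost surely appreciable.

The \emph{view} from $(a,b)$ is obtained by applying $(x,y)\mapsto(x,N(y-a-bx))$, keeping the points of finite height, and taking standard parts. By the ergodic theorem, the view from a random point of a window is distributed as $Z$. Our usual window is $\Omega=\{|a|<1,\ |a+b|<1\}$, whose lines lie in $T$.

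Almost every view avoids any given null set of points or of pairs. For pairs this holds because views have no vertical pairs, and a pair with $|x-x'|\ge\delta$ appears in the tube $T_m$ of a view with probability $O(m^2/\delta N^2)$.

\begin{lemma}\label{lem:closed}
Let $P',Q'$ be internal subsets of $P\cap T$ and $Q\cap T$. If almost every pair of $P'$ has its blocker in $Q'$, then $\mu_Q(Q')\ge K\mu_P(P')$.
\end{lemma}

\begin{proof}
Assume $\mu_P(P')>0$. Take the view from a random point of $\{|a|\le3,\ |b|\le1\}$, and keep only $P'$ and $Q'$. This is a simple process. All points of $T$ are seen with the same probability. The counts are uniformly integrable, since they are dominated by those of $Z$. So the ratio is $\mu_Q(Q')/\mu_P(P')$.
\end{proof}

\subsection{Lifts}

A \emph{lift} of a realization is a function $h\colon P\cup Q\to\rr$ with $h(q)=(1-\lambda)h(p)+\lambda h(p')$ for every pair and its blocker. The lifts form a vector space $L$ containing $1,x,y$.

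A tuple of lifts $f=(f_1,\dots,f_e)$ with $f_1=x$ is \emph{steady} if the empirical law of $(f,y/m)$ on $P\cap T_m$ converges to $\nu\otimes\mathrm{unif}[-1,1]$ as $m\to\infty$. Here $\nu$ must be a probability measure on $\rr^e$ that is not supported on a hyperplane. For instance, $(x)$ is steady.

\begin{lemma}\label{lem:steady}
Let $f$ be steady. Then the $\mu_Q$-law of $(f,y)$ is $K$ times its $\mu_P$-law. Hyperplanes are $\nu$-null, and no nonzero polynomial vanishes on the support of $\nu$. Moreover, $e$ is bounded in terms of $K$.
\end{lemma}

\begin{proof}
The preimage of a convex set under a tuple of lifts contains the blockers of its pairs. \Cref{lem:closed} and the equality of total masses give the first claim. They also show that \cref{lem:zero-one} applies to affine functions of $f$. So a hyperplane has mass $0$ or $1$, and hence mass $0$.

We show by induction on $j$ that for $\nu\otimes\nu$-almost every pair, the segment between them contains $j$ points of the support. If this holds for $j$, it holds almost surely for $(f(p),f(q))$, whose law is at most $K\nu\otimes\nu$. The point $f(p')$ gives one more. Thus a polynomial vanishing on the support vanishes on every line joining two of its points. The Zariski closure of the support is then an affine subspace, so it is $\rr^e$.

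For the last claim we use the rank bound of Barak, Dvir, Wigderson, and Yehudayoff \cite{BDWY}. Suppose that a complex matrix with $M$ columns has at most $3$ nonzero entries per row and at least $k$ per column, and that the supports of two columns share at most one row. Then its rank is at least $M-(3M/2k)^2$.

Let $n=|P\cap T|$, and consider the triples $(p,q,p')$ in $T$. Repeatedly delete any point in fewer than $n/(8K+16)$ remaining triples. At least $n^2/4$ triples survive, so at least half of $P\cap T$ does. The lift relations of the surviving triples form a matrix as above, of corank at most $144(K+2)^4$. Its kernel contains $1,f_1,\dots,f_e$. These are independent on the surviving points because hyperplanes are null.
\end{proof}

The existence of a steady $e$-tuple is a $G$-invariant analytic event, so it has probability $0$ or $1$. \emph{Let $e$ be maximal such that it has probability $1$}, and let $f$ be a steady $e$-tuple of our realization.

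The next lemma says that any function on $T$ looks steady in a typical view, apart from possibly being supported on a hyperplane.

\begin{lemma}\label{lem:sample}
Let $g$ be an internal vector-valued function on $P\cap T$, finite almost everywhere. There is a measurable family of probability measures $\nu_{a,b}$, indexed by the standard points of $\Omega$, with the following property. In almost every view, the empirical law of $(\st g,y/m)$ on $P\cap T_m$ converges to $\nu_{a,b}\otimes\mathrm{unif}[-1,1]$, where $(a,b)$ is the standard part of the viewpoint. If $g=f$, then $\nu_{a,b}=\nu$.
\end{lemma}

\begin{proof}
Let $\varphi,\psi$ be continuous and compactly supported, with $\int\psi=1$. Put
\[
A_w(a,b)=\frac1{wN}\sum_{p\in P\cap T}\varphi(g(p))\,\psi\Bigl(\frac{y_p-a-bx_p}{w}\Bigr).
\]
We use $w=m/N$ with $m$ standard, and $w=\eps$ with $\eps$ small and standard. Expand the inner product of two such functions in $L^2(\Omega)$ as a sum over pairs $p,p'$.

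A pair with $|x-x'|\ge\delta$ contributes $\varphi(g(p))\varphi(g(p'))/(N^2|x-x'|)$ if its line is in $\Omega$, and $0$ otherwise. This does not depend on the widths or on the choices of $\psi$. The only exceptions are pairs whose line is within $O(\eps/\delta)$ of the boundary of $\Omega$, and their total contribution tends to $0$ with $\eps$. The terms $p=p'$ contribute $O(1/m)$. The remaining terms contribute $O(\sup_x\rho[x-\delta,x+\delta])$. This follows from \cref{lem:intensity} and the ergodic theorem when both widths are $m/N$, and from equidistribution otherwise.

Letting $\eps\to0$ and then $\delta\to0$ gives $\limsup_{\eps\to0}\|A_{m/N}-A_\eps\|^2=O(1/m)$. So $A_\eps$ converges to a function $A$ that is independent of $\psi$, and $\|A_{m/N}-A\|^2=O(1/m)$. Like $A_\eps$, the function $A$ depends only on the standard part of $(a,b)$. As $m$ runs over powers of two, $A_{m/N}\to A$ almost everywhere. Use countably many $\varphi,\psi$, and define $\nu_{a,b}$ by $\int\varphi\,d\nu_{a,b}=A(a,b)$. No mass is lost, since $g$ is finite almost everywhere. For $g=f$, steadiness gives $A=\int\varphi\,d\nu$.
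\end{proof}

\subsection{Flexes}

For a tube $T'$, consider the triples $(p,q(p,p'),p')$ with $p,p'\in P\cap T'$. Keep those whose blocker belongs to two such triples on different lines. They are the edges of a hypergraph $H(T')$, whose vertices are $P\cap T'$ and the blockers kept.

A \emph{flex} of $H(T')$ assigns a vector $\xi\in\rr^2$ to each vertex so that $\xi(q)-(1-\lambda)\xi(p)-\lambda\xi(p')$ is parallel to $pp'$ on each edge. The flexes form the Zariski tangent space of the variety of placements in which all edges are collinear. Let $L_0\subset L$ be the span of $1,y,f_1,\dots,f_e$. For $h_0,h_1,h_2\in L_0$ near zero, this variety contains the placement
\begin{equation}\label{eq:family}
\Bigl(\frac{x+h_1}{1+h_0},\ \frac{y+h_2}{1+h_0}\Bigr).
\end{equation}
Its derivatives $(h_1-h_0x,\ h_2-h_0y)$ are the \emph{trivial} flexes. We call $T'$ \emph{rigid} if all flexes of $H(T')$ are trivial.

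\begin{lemma}\label{lem:propagate}
Every $p\in P\cap T$ lies in an edge of $H(T)$ with almost every $p'$. Let $P'$ be internal, with $\mu_P(P')\ge1-\frac1{2K+2}$. An internal flex of $H(T)$ that vanishes on $P'$ vanishes identically. One that is finite on $P'$ is finite at almost every point of $P\cap T$ and of $Q\cap T$.
\end{lemma}

\begin{proof}
For infinitesimal $c$, the points that block at least $cN$ pairs of $P'$ block almost all of its pairs. Let $Q'$ be the set of points that block $cN$ pairs of $P'$ for some appreciable $c$. \Cref{lem:closed} and overspill give $\mu_Q(Q')\ge K\mu_P(P')$. The pairs blocked by one point are disjoint, and lines are null. So each point of $Q'$ blocks two pairs of $P'$ whose lines make an appreciable angle. Taking $P'=P\cap T$ proves the first claim, because $q(p,\cdot)$ is injective.

A flex that is zero, or finite, on $P'$ is therefore so on $Q'$. For any $p$, the points $p'\in P'$ with $q(p,p')\in Q'$ have measure at least $1/2$. Each determines the component of $(1-\lambda)\xi(p)$ normal to $pp'$, and two of these lines make an appreciable angle. Always $\lambda\ne1$, and for almost every $p$ the number $1-\lambda$ is appreciable for almost every $p'$. This proves both statements on $P$. They extend to $Q$ by using two lines through each blocker again.
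\end{proof}

We now reach the key step. In a very thin tube all edges are almost parallel, so the normal component of a flex becomes a lift. The maximality of $e$ says that this lift cannot be new.

\begin{proposition}\label{prop:rigid}
Almost surely, $T_m$ is rigid for all large $m$.
\end{proposition}

\begin{proof}
It suffices to show that $T=T_N$ is rigid. Suppose that $\xi=(\xi^x,\xi^y)$ is a nontrivial internal flex. Minimize $\max_{P'}|\xi-\xi'|$ over trivial flexes $\xi'$ and over internal sets $P'$ containing a fraction $1-\frac1{2K+2}$ of $P\cap T$. By \cref{lem:propagate}, the minimum is positive. After subtracting and scaling, it equals $1$ and is attained at $\xi'=0$. Then $\xi$ is finite almost everywhere. We will show that $\xi$ is almost everywhere infinitely close to a trivial flex, which contradicts this normalization.

\emph{Step 1: a functional equation.} In almost every view, all triples are edges of $H(T)$, and $f$ and $\xi$ are finite at all points. If the viewpoint is $(a,b)$, the slopes in $T$ of these edges are infinitely close to $b$. Hence $\zeta=\st(\xi^y-b\xi^x)$ is a lift of the view, as is $\st f$.

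Apply \cref{lem:sample} to $(f,\xi)$. Views are distributed as $Z$, and $e$ is maximal, so the limit law of $(\st f,\zeta)$ is almost surely supported on a hyperplane. The marginal $\nu$ is not. So on this support $\zeta$ is an affine function of $z=(x,z_2,\dots,z_e)=\st f$, say
\[
\Phi(a,b;z)=\alpha(a,b)+\beta(a,b)x+\sum_{i\ge2}\gamma_i(a,b)z_i.
\]
The coefficients are measurable functions of the standard point $(a,b)\in\Omega$. Average over the views, and omit standard parts from the notation. For almost every $p$ and almost every $b$ with $(y_p-bx_p,b)\in\Omega$, we obtain
\begin{equation}\label{eq:functional}
\xi^y(p)-b\,\xi^x(p)=\Phi(y_p-bx_p,\,b;\,f(p)).
\end{equation}
The left side is affine in $b$, and $(f,y)$ has law $\nu\otimes\mathrm{unif}$. So for $\nu$-almost every $z$ there are measurable functions $u,w$ of one variable such that, almost everywhere on $\Omega$,
\begin{equation}\label{eq:ridge}
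\Phi(a,b;z)=u(a+bx)+b\,w(a+bx).
\end{equation}

\emph{Step 2: the coefficients are locally bounded.} Choose $e+2$ such points $z^i$, with distinct abscissae $x_i$, any $e+1$ of which are affinely independent. Then $\sum_it_i\Phi(\cdot;z^i)=0$ with all $t_i\ne0$. Work in a small disc in $\Omega$. The functions $u,w$ belonging to the $z^i$ are bounded outside sets of arbitrarily small measure. Along a line $a+bx_j=\text{const}$, each other argument $a+bx_i$ moves at a fixed nonzero speed. Thus, on almost every such line, $\Phi(\cdot;z^j)$ is bounded by a fixed constant for most $b$. It is affine in $b$ there, so it is essentially bounded on a smaller disc. The coefficients of $\Phi$ are linear combinations of the $\Phi(\cdot;z^j)$.

\emph{Step 3: solving the equation.} By \eqref{eq:ridge}, $(\partial_b-x\partial_a)^2\Phi(\cdot;z)=0$ in the sense of distributions, for $\nu$-almost every $z$. This expression is a polynomial in $z$, so by \cref{lem:steady} it vanishes identically. Comparing coefficients shows that each $\gamma_i$ is affine and that
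\[
\alpha_{bb}=0,\qquad\beta_{bb}=2\alpha_{ab},\qquad\alpha_{aa}=2\beta_{ab},\qquad\beta_{aa}=0.
\]
Differentiating once more, all third derivatives of $\alpha$ and $\beta$ vanish. Consequently
\[
\Phi=F_0(z)+aF_1(z)+bF_2(z)+(c_1a+c_2b)(a+bx)
\]
with $F_0,F_1,F_2$ affine and $c_1,c_2$ constant. Substituting $a=y-bx$ in \eqref{eq:functional} gives, almost everywhere,
\[
\xi^y=F_0(f)+(F_1(f)+c_1y)\,y,\qquad \xi^x=-F_2(f)-c_2y+(F_1(f)+c_1y)\,x.
\]
The right sides form a trivial flex.
\end{proof}

We record two consequences. First, normalize the coefficients of a nonzero internal element of $L_0$ and apply \cref{lem:steady}. Its zero set is null for $\mu_P$ and $\mu_Q$. So the nonzero elements of $L_0$ vanish at $o(m)$ points of $T_m$, uniformly.

Second, suppose that $T'$ is rigid and $H(T')$ is connected. Then
\begin{equation}\label{eq:all-lifts}
\text{a function satisfying the lift relation on $H(T')$ is the restriction of an element of $L_0$.}
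\end{equation}
Indeed, for such a function $h$, the field $(0,h)$ is a flex. So $h=h_2-h_0y$ and $h_1=h_0x$ on the vertices. Along an edge, $h_0,h_1,x$ are affine and $x$ is not constant, so $h_0$ is constant. By connectivity it is constant on $H(T')$, which proves \eqref{eq:all-lifts}. Applying this to all large $T_m$ gives $L=L_0$.

\section{Arithmetic of rigid tubes}\label{sec:arith}

Put $d=\dim L-1$. Evaluation of lifts places every point of $P\cup Q$ in $\rr^d\subset\mathbb P^d$, with each triple still collinear. We call this the \emph{lifted} configuration. Hyperplanes and frames below refer to it. A \emph{frame} is a list of $d+2$ points in general position.

\subsection{Good tubes}

Choose $c_0\in(0,1)$ with $(\rho\otimes\rho)\{|x-x'|<c_0\}<10^{-3}$. A pair is \emph{close} if $|x-x'|<c_0$. A tube of width $m$ is \emph{regular} if it contains between $1.9m$ and $2.1m$ points of $P$, at most $3Km$ points of $Q$, and at most $m^2/100$ close pairs.

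A tube $T$ of width $m$ is \emph{$\delta$-good} if it is regular and rigid, every hyperplane contains at most $\delta m$ of its points, and each point of $P\cap T$ has at most $\delta m$ of its triples in $T$ missing from $H(T)$. By \cref{sec:rigid}, for each $\delta>0$, almost surely $T_m$ is $\delta$-good for all large $m$. We always take $\delta<1/(10d+20)$. Then $H(T)$ is connected, and a greedy choice finds a frame among any $(d+2)\delta m$ points of $P\cap T$.

\begin{lemma}\label{lem:finite}
Let $T$ be a $\delta$-good tube of width $m$.
\begin{enumerate}
\item No three lifted points of $P\cap T$ are collinear.
\item The coordinates of the lifted vertices of $H(T)$, in any frame chosen among them, are algebraic. They belong to a finite list that depends only on $m$, $K$ and $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near our placement, the variety of planar placements of $H(T)$ lies in a manifold whose tangent space is the space of flexes. By rigidity, \eqref{eq:family} is a submersion onto this manifold. So every nearby placement has the form \eqref{eq:family}, and is a projection of the lifted configuration. By (A), in one of these placements $P\cap T$ is in general position. This proves (1).

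Now take an infinitesimal deformation $\Xi$ of the lifted vertices that keeps the edges collinear. Its planar part is a flex, hence trivial. Subtracting an infinitesimal projective transformation of $\mathbb P^d$, we may assume that the planar part is zero. On an edge, $\Xi(q)-(1-\lambda)\Xi(p)-\lambda\Xi(p')$ is then parallel to the lifted edge and has zero abscissa. So it vanishes. By \eqref{eq:all-lifts}, the coordinates of $\Xi$ are in $L$. Thus $\Xi$ is itself projective.

Once a frame is fixed, our configuration is therefore an isolated point of a variety over $\mathbb Q$ that depends only on the hypergraph and the frame. There are finitely many such varieties, each with finitely many isolated points, all algebraic.
\end{proof}

\subsection{Agreement between tubes}

Each good tube has its own algebraic coordinates. We show that most tubes of a fixed width share one integral structure.

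Let $C_0=6/c_0$. Fix $\delta<10^{-3}$ so small that $\delta'=(d+2)\delta$ satisfies $4\delta'<0.3/C_0^2$. In this subsection, \emph{good} means $\delta$-good of width $m$. Let $F(a,b)=|P\cap T_m(a,b)|^2$ if $T_m(a,b)$ is not good, and let $F(a,b)=0$ otherwise.

A good tube is \emph{excellent} if two conditions hold for every $R=2^jm$, $j\ge0$. The concentric tube of width $R$ is regular. The average of $F$ over the square of half-side $C_0R$ around its parameters is at most $\delta m^2$.

By \cref{lem:intensity}, $|P\cap T_m|/2m\to1$ in $L^2$, so $\mathbb EF=o(m^2)$. By the maximal ergodic theorem, $T_m$ is excellent with probability $1-o(1)$. Call a pair \emph{covered} if its triple is an edge of $H(T)$ for some excellent tube $T$. We fix $m$ so large that the expected number of uncovered pairs in $T_m$ is at most $m^2/100$.

A set $B\subset P$ is \emph{polarized} if each good tube has at most $\delta'm$ points in $B$, or at most $\delta'm$ points in $P\setminus B$.

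\begin{lemma}\label{lem:agree}
In almost every realization, every polarized set satisfies the same alternative in all excellent tubes.
\end{lemma}

\begin{proof}
Say that $T_m$ is excellent, and let $R=2^jm$. Suppose that $B$ contains between $10\%$ and $90\%$ of $P\cap T_R$. Then $B$ separates at least $0.3R^2$ pairs of $T_R$ that are not close. Each lies in $T_m(a,b)$ for a set of parameters of area at least $4m^2$, contained in $[-C_0R,C_0R]^2$. So the average number of separated pairs in $T_m(a,b)$ over this square is at least $0.3m^2/C_0^2$. However, a good tube has at most $3\delta'm^2$ separated pairs, and the other tubes add at most $\delta m^2$ to the average. This contradicts the choice of $\delta$.

A set containing $90\%$ of $P\cap T_R$ contains $40\%$ of $P\cap T_{2R}$. Hence the majority is the same for all $R$. Tubes of width $R$ around two fixed lines differ in $o(R)$ points, which completes the proof.
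\end{proof}

Represent the points in the finite list of \cref{lem:finite} for width $m$ by vectors, which we call \emph{model vectors}. Let $k\subset\rr$ be the number field generated by their entries. Choose a finite set $S$ of places of $k$, containing the infinite ones, such that the ring $O_S$ of $S$-integers is a principal ideal domain. Enlarge $S$ so that, in each configuration of the list, the entries are in $O_S$, and the nonzero maximal minors and the coefficients of the relations on edges are units.

Fix a typical realization and an excellent tube in it. Use a frame of this tube as coordinates on $\mathbb P^d$. Every $k$-rational point $z$ has a primitive representative $\hat z\in O_S^{d+1}$, unique up to a unit.

\begin{lemma}\label{lem:units}
If $p,p'$ is a covered pair with blocker $q$, then all three points are $k$-rational, and $\hat q=\alpha\hat p+\beta\hat p'$ with $\alpha,\beta\in O_S^\times$.
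\end{lemma}

\begin{proof}
If a good tube $T$ has more than $\delta'm$ rational points of $P$, they contain a frame, and so all vertices of $H(T)$ are rational. Thus the rational points form a polarized set. By \cref{lem:agree}, every excellent tube $T$ is rational. Its vertices are represented by the images of model vectors $u$ under some $g\in\GL_{d+1}(k)$.

Let $v\notin S$, and let $\|\cdot\|_v$ be the maximum norm. The model vectors that lie in a hyperplane modulo $v$ lie in a hyperplane over $k$, by the choice of $S$. So for every nonzero linear form $\ell$ over $k$, all but $\delta m$ of them satisfy $|\ell(gu)|_v=\|\ell\circ g\|_v$. This holds in every rational good tube. Hence, for any two nonzero forms $\ell,\ell'$, the rational points with $|\ell(p)|_v\le|\ell'(p)|_v$ form a polarized set.

Compare $T$ with the reference tube, for which $g$ is the identity. \Cref{lem:agree} shows that $\|\ell\circ g\|_v\le\|\ell'\circ g\|_v$ if and only if $\|\ell\|_v\le\|\ell'\|_v$. So $g$ is a scalar multiple of an isometry at every $v\notin S$. Scale $g$ so that its entries generate $O_S$. Then $g\in\GL_{d+1}(O_S)$. The vectors $gu$ are primitive and satisfy the same relations as the model vectors.
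\end{proof}

\subsection{Three collinear points}

It remains to bound $\alpha$ and $\beta$ at the places of $S$. For this we use tubes much wider than $m$.

\begin{proof}[Proof of \cref{thm:main}]
Suppose that the theorem fails. By \cref{prop:exists}, a simple process exists, and we keep the notation above. Normalize the absolute values so that the product formula holds. By Dirichlet's $S$-unit theorem, we can choose the representatives $\hat z$ so that $\|\hat z\|_v\asymp\mathcal H(z)$ for all $v\in S$, where $\mathcal H(z)$ is the geometric mean of these norms.

Fix $\delta''<\delta/(|S|+1)$. Uncovered pairs form an invariant family, so their intensity is Lebesgue in the heights. Their expected number in $T_M$ is therefore at most $M^2/100$ for every $M$. Fix $M$ so large that, with probability at least $0.8$, the tube $T_M$ is $\delta''$-good and has at most $M^2/10$ uncovered pairs.

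Let $T$ be any such tube in our realization. Its rational points contain a frame. By \cref{lem:finite}, the rational vertices $z$ of $H(T)$ are represented by vectors $gu_z$, where $g\in\GL_{d+1}(k)$ and the $u_z$ come from a fixed finite subset of $k^{d+1}$. Since this subset is finite, there is $c>0$, independent of $g$, such that for each $v\in S$ the vectors $u_z$ with $\|gu_z\|_v<c\|g\|_v$ do not span. So at most $|S|\delta''M$ vertices satisfy this inequality for some $v$. Call them \emph{exceptional}.

The tube $T$ has at least $1.8M^2$ pairs, and each vertex is in at most $2.1M$ triples. Hence at least $M^2$ pairs are covered, are not close, and span an edge of $H(T)$ with no exceptional vertex. For such an edge write $u_q=\alpha_0u_p+\beta_0u_{p'}$ and $\hat z=t_zgu_z$. The nonzero number $\alpha_0$ belongs to a fixed finite set, and $\alpha=\alpha_0t_q/t_p$. Therefore
\[
|\alpha|_v\asymp\frac{\|\hat q\|_v}{\|\hat p\|_v}\asymp\frac{\mathcal H(q)}{\mathcal H(p)}\qquad(v\in S),
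\]
with constants independent of $T$. By \cref{lem:units}, $\alpha$ is an $S$-unit, so the product of the left sides is $1$. Thus $|\alpha|_v\asymp1$ for all $v\in S$, and $\alpha$ lies in a fixed finite set. The same holds for $\beta$.

For large $R$, at least half of the tubes $T_M(a,b)$ with $|a|,|b|\le R$ are of this kind. A pair that is not close lies in them for a set of parameters of area at most $4M^2/c_0$. So $T_{4R}$ contains at least $c_0R^2/2$ pairs whose coefficients lie in a fixed finite set. For one choice of $\alpha,\beta$, there are $\Omega(R^2)$ pairs with $\alpha\hat p+\beta\hat p'=\hat q$. There are only $O(R)$ vectors $\hat p$, $\hat p'$ and $\hat q$.

We use a standard consequence of the theorems of Balog--Szemer\'edi--Gowers, Freiman, and Roth \cite{TV}. Let $X,Y,W$ be subsets of a torsion-free abelian group, each of size at most $CR$. If at least $cR^2$ pairs in $X\times Y$ have their sum in $W$, and $R$ is large in terms of $c$ and $C$, then $X$ contains a nontrivial three-term arithmetic progression.

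Hence three of the vectors $\alpha\hat p$ form a progression. The corresponding lifted points of $P\cap T_{4R}$ are collinear. But $T_{4R}$ is $\delta$-good for large $R$, and this contradicts \cref{lem:finite}.
\end{proof}

\begin{proof}[Proof of \cref{cor:high}]
Let $d\ge3$, and let $P\subset\rr^d$ be in general position. Project from a vertex $p$ of its convex hull onto a hyperplane separating $p$ from the other points. The image of $P\setminus\{p\}$ is in general position in $\rr^{d-1}$. A relative interior point of a $(d-1)$-simplex with vertex $p$ projects to a relative interior point of the image of the opposite face. So $b_d(n)\ge b_{d-1}(n-1)$. By induction, $b_d(n)\ge b(n-d+2)$, and \cref{thm:main} applies.
\end{proof}

\section{Remarks}

Our argument gives no explicit rate of growth for $b(n)/n$. In particular, it does not prove Pinchasi's stronger conjecture $b(n)=\Omega(n\log n)$, recorded in \cite{PW}.

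Straight lines are essential in \cref{sec:rigid,sec:arith}. The proof therefore says nothing about the versions of the conjecture for pseudolines or for partitions into crossing families, which are also stated in \cite{PW}. We have not treated sets with a bounded number of points on each line either.

\end{document}
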